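\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\pu}{{\mathbb{P}^1}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\tbif}{T_{\rm bif}}
\newcommand{\mubif}{\mu_{\rm bif}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\title[Laminarity of bifurcation currents]{Laminarity of bifurcation currents: a curvature estimate in parameter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every holomorphic family of rational maps, and for every $k$, the current $\tbif^k$ is laminar outside the support of $\tbif^{k+1}$, with stable families as leaves. This answers a question of Dujardin and extends his results on cubic polynomials. The support cannot be dropped from the statement: we construct a family of polynomials whose bifurcation current is not laminar.
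\end{abstract}

\maketitle

\section{Introduction}

Let $(f_\la)_{\la\in\Lambda}$ be a holomorphic family of rational maps of degree $d\geq2$, parameterized by a connected complex manifold of dimension $m$. Its bifurcation current is $\tbif=dd^cL$, where $L(\la)$ is the Lyapunov exponent of the measure of maximal entropy \cite{DeM}. The supports of the powers $\tbif^k$ form a decreasing sequence of closed sets. One expects a typical parameter in the $k$-th set, but not in the next one, to have $m-k$ moduli of deformation. In the language of currents, $\tbif^k$ should be \emph{laminar} there, that is, an integral of compatible $(m-k)$-dimensional submanifolds.

This circle of ideas comes from Dujardin's study \cite{Du2} of the cubic polynomials $z^3-3c^2z+2c^3+v$. In that family $\tbif=T^++T^-$, where $T^\pm$ is attached to the critical point $\pm c$. Write $\C^\pm$ for the set where $\pm c$ has bounded orbit. Dujardin proved that $T^+$ is laminar outside $\partial\C^+\cap\partial\C^-$, and that the measure $\mubif=T^+\wedge T^-$ has no local product structure. Bassanelli and Berteloot \cite{BB} obtained uniform laminarity for quadratic rational maps in regions with an attracting cycle. In both works, laminarity is established where one of the two critical points is passive. Whether $\tbif^k$ is laminar outside $\supp(\tbif^{k+1})$ is asked in \cite[\S3]{Du4}, where the question is left open even for cubics. We answer it in general.

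\begin{theo}\label{theo:main}
In every holomorphic family of rational maps and for every $1\leq k<m$, the current $\tbif^k$ is laminar in $\Lambda\setminus\supp(\tbif^{k+1})$. Its leaves are stable families of dimension $m-k$.
\end{theo}

The same holds for the currents of individual critical points (Theorem \ref{theo:marked} below), which gives the following.

\begin{coro}
In the space of cubic polynomials, $T^+$, $T^-$ and $\tbif$ are laminar outside $\supp(\mubif)$.
\end{coro}

Recall that $\supp(\mubif)$ is strictly smaller than $\partial\C^+\cap\partial\C^-$; see \cite{DF,IM}.

\medskip

Let us explain the mechanism. Fix holomorphic maps $a_1,\dots,a_k:\Lambda\to\pu$, critical or not, with $1\le k<m$, and put
$$p=m-k,\qquad a_i^n(\la)=f_\la^n(a_i(\la)),\qquad \xi_n=(a_1^n,\dots,a_k^n):\Lambda\to(\pu)^k .$$
Let $dw$ be the normalized spherical volume on $(\pu)^k$. The currents
$$S_n=d^{-kn}\int[\xi_n^{-1}(w)]\,dw$$
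converge to $S=T_{a_1}\wedge\dots\wedge T_{a_k}$, where $T_a$ is the bifurcation current of $a$. In a chart, let $\Jac\xi_n$ be the product of the $k$ singular values of $d\xi_n$. Along a regular fiber of $\xi_n$, the form $dd^c\log\Jac\xi_n$ is a constant negative multiple of the Ricci form. The next theorem therefore computes the average curvature of the fibers, up to a bounded error.

\begin{theo}\label{theo:curv}
In the sense of currents,
$$dd^c\big(\log(\Jac\xi_n)\,S_n\big)=kn\;\tbif\wedge S+O(1).$$
\end{theo}

For cubics, this says that the curves $f^n(c)=w$ have on average a curvature measure equal to $-2\pi 3^n(n\mubif+O(1))$. It is a local and quantitative counterpart, for generic $w$, of the genus growth in \cite{Du2}. Compare also the Euler characteristic formula of \cite{BKM}.

Where the main term vanishes, the normalized curvature stays bounded, and we deduce that most of each fiber is made of large graphs. We obtain more than laminarity. A current is \emph{strongly approximable} if its leaves of size $r$ miss a mass $O(r^2)$ (see \S\ref{subs:lamin}), and this property characterizes the complement of the support.

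\begin{theo}\label{theo:marked}
Let $S=T_{a_1}\wedge\dots\wedge T_{a_k}$ and let $U\subset\Lambda$ be open.
\begin{enumerate}
\item If $\tbif\wedge S=0$ in $U$, then $S$ is laminar in $U$.
\item If $R\leq S$ is any woven current in $U$, almost all of its leaves are stable. In particular $\tbif\wedge R=0$ when $R$ is uniformly woven.
\item $S$ is strongly approximable in $U$ if and only if $\tbif\wedge S=0$ in $U$.
\end{enumerate}
\end{theo}

For cubics, (2) says that no uniformly woven piece of $T^+$ intersects $T^-$. This strengthens the absence of product structure proved in \cite{Du2}.

\medskip

One may still ask whether laminarity, without any rate, holds on the whole of $\Lambda$. It does not.

\begin{theo}\label{theo:non}
\begin{enumerate}
\item There is a family of polynomials of degree $6$, parameterized by a bidisk, whose bifurcation current is not woven, hence not laminar.
\item If $T^+$ is laminar in the whole space of cubic polynomials, then the boundary of the Mandelbrot set has zero area.
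\end{enumerate}
\end{theo}

We do not decide whether $T^+$ is laminar in all of $\cc^2$. By (2), a positive answer would settle a well-known open problem.

\medskip

Several ideas below are borrowed. That bounded genus or curvature produces a laminar or woven limit is due to Dujardin, Dinh and De Th\'elin (see \cite{Di,dT1,dT2} and the survey \cite{Du5}); we prove the quantitative version that we need. Reducing to curves by the Sibony--Wong theorem is a device used in \cite{Du3}. Parametric expansion was obtained from area estimates, for one marked point, by De Th\'elin, Gauthier and Vigny \cite{DGV}. The link between $dd^cL$ and ramification is central in \cite{BBD}. Ji and Xie \cite{JX} use woven currents in $\Lambda\times\mathbb P^N$, with $\dim\Lambda=1$, to show that bifurcations force superlinear genus growth; Theorem \ref{theo:marked}(2) is in the same spirit. Lemma \ref{lem:taylor} is the uniqueness argument of Bianchi, Ji and Xie \cite{BJX}.

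Section \ref{sec:prel} collects preliminaries. Theorem \ref{theo:curv} is proved in Section \ref{sec:curv}. Theorems \ref{theo:main} and \ref{theo:marked}(1) are proved in Section \ref{sec:lamin}, and the remaining statements in Section \ref{sec:non}.

\section{Preliminaries}\label{sec:prel}

\subsection{Stable families and passive points}

A family is \emph{stable} if its Julia sets $J_\la$ locally move holomorphically, compatibly with the dynamics. A \emph{marked point} is a holomorphic map $a:\Lambda\to\pu$. It is \emph{passive} where $(a^n)$ is a normal family, and \emph{active} elsewhere. Each of the following is equivalent to stability \cite[Thm.~4.2]{McM1}, \cite{DeM}: the periods of the attracting cycles are locally bounded; $L$ is pluriharmonic; all critical points (when marked) are passive. We apply these words to a submanifold of $\Lambda$ by restricting the family. Derivatives are measured in the spherical metric.

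\begin{lem}\label{lem:taylor}
Let $\Phi_n$ be holomorphic maps from a neighborhood of $x_0\in\cc^N$ to $(\pu)^k$. Let $\alpha_1,\alpha_2$ be holomorphic disks with $\alpha_j(0)=x_0$ and $\alpha_1-\alpha_2=t^qv+O(t^{q+1})$. If both sequences $(\Phi_n\circ\alpha_j)$ are normal near $0$, then $\|d\Phi_n(x_0)v\|$ is bounded.

In particular, two passive marked points of a connected family which take the same value $z_0$ at $\la_0$ coincide, provided that $\sup_n|(f^n_{\la_0})'(z_0)|=\infty$.
\end{lem}

\begin{proof}
Use rotations of $\pu$ to send $\Phi_n(x_0)$ to $0$. By equicontinuity, $\Phi_n\circ\alpha_1-\Phi_n\circ\alpha_2$ is uniformly bounded on a fixed disk. Its Taylor coefficient of order $q$ is $d\Phi_n(x_0)v$, so Cauchy's estimate applies. For the last assertion take $\Phi_n(\la,z)=f_\la^n(z)$.
\end{proof}

\begin{lem}\label{lem:dense}
Let $a$ be a passive marked point of a connected family. If for one parameter $\la_0$ the orbit of $a(\la_0)$ accumulates at every point of $J_{\la_0}$, then the family is stable.
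\end{lem}

\begin{proof}
Let $q_0$ be a repelling point of period $l$ of $f_{\la_0}$. Some subsequence of $(a^n)$ converges to a marked point $q$ with $q(\la_0)=q_0$, and $q$ is passive. By Lemma \ref{lem:taylor}, $q$ is locally the continuation of $q_0$, so $f^l(q)=q$ everywhere.

If $q$ were attracting at some parameter, $(a^n)$ would converge to the cycle of $q$ on an open set, hence everywhere by Vitali's theorem. This is false at $\la_0$. So the multiplier of $q$ has modulus at least $1$, and by the minimum principle $q$ is everywhere repelling. In particular, the continuations of distinct repelling points never collide.

The number of non-repelling fixed points of $f_{\la_0}^n$, counted with multiplicity, is bounded independently of $n$. By counting fixed points, the same bound holds for every $f^n_\la$. The periods of attracting cycles are therefore bounded.
\end{proof}

\subsection{Bifurcation currents}\label{subs:currents}

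We normalize $dd^c\log|z|=\delta_0$. Let $\omega$ be the Fubini--Study form of mass $1$ on $\pu$, and $\beta=dd^c\|\la\|^2$. The trace measure of a positive current $R$ of bidimension $(p,p)$ is $\sigma_R=R\wedge\beta^p$.

Our estimates are local. Let $\bb$ be the unit ball of $\cc^m$. Assume that the family and the $a_i$ are defined on $2\bb$, with holomorphic lifts $F_\la:\cc^2\to\cc^2$ (homogeneous) and $\tilde a_i:2\bb\to\cc^2$ such that
\begin{equation}\label{eq:C0}
C_0^{-1}\leq\|F_\la(Z)\|\leq C_0\ \text{ for }\|Z\|=1,\qquad C_0^{-1}\leq\|\tilde a_i\|\leq C_0 .
\end{equation}
Below, $K$ is a compact subset of $\bb$ and $\theta$ is a real test form of bidegree $(p,p)$ in $\bb$. \emph{The positive constants $c,\delta,\e,M$ depend only on $m,d,C_0$, and $C$ may also depend on $K$ or $\theta$.}

The functions $u_{i,n}=d^{-n}\log\|F_\la^n(\tilde a_i)\|$ are smooth, psh and uniformly bounded. They converge to a function $u_{i,\infty}$, and $|u_{i,n}-u_{i,\infty}|\leq Cd^{-n}$. For $n\leq\infty$ put
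$$T_{i,n}=dd^cu_{i,n},\qquad S_n=T_{1,n}\wedge\dots\wedge T_{k,n},\qquad\sigma_n=\sigma_{S_n}.$$
Thus $T_{i,n}=d^{-n}(a_i^n)^*\omega$ for finite $n$, while $T_{i,\infty}=T_{a_i}$ and $S_\infty=S$. Since $T_{i,n}^2=0$, we have $T_{a_i}\wedge S=0$. By \cite{DeM}, a marked point $a$ is passive if and only if $T_a=0$. Moreover $L$ is continuous and psh, and when the critical points are marked, $\tbif$ is the sum of their currents, with multiplicities.

Let $\hat f(\la,z)=(\la,f_\la(z))$ and $\hat T_r=d^{-r}(\hat f^r)^*\omega$. There is $M>1$ with $\|\hat T_r\|_{C^3(\bb\times\pu)}\leq CM^r$. The restriction $\mu_{\la,r}$ of $\hat T_r$ to $\{\la\}\times\pu$ converges to the measure of maximal entropy $\mu_{\la,\infty}=\mu_\la$, and its potentials converge at rate $d^{-r}$. Hence
\begin{equation}\label{eq:fiber}
|\langle\mu_{\la,r}-\mu_{\la,r'},\phi\rangle|\leq Cd^{-r}\,\mathrm{Mass}(dd^c\phi)\qquad(r\leq r'\leq\infty).
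\end{equation}

Write $\|\psi\|_*\leq A$ if $\psi$ is the difference of two smooth psh functions bounded by $A$ on $\bb$. For smooth functions $h$ on $\bb$ and $\phi$ on $\bb\times\pu$, we have
\begin{equation}\label{eq:star}
\|h\|_*\leq C\|h\|_{C^2},\qquad\|\phi(\la,a_i^n(\la))\|_*\leq Cd^n\|\phi\|_{C^2}.
\end{equation}
For the second bound, add a multiple of $\|\la\|^2+d^nu_{i,n}$.

\begin{lem}\label{lem:compare}
If $\|\psi\|_*\leq A$ and $n\leq n_1,\dots,n_k\leq\infty$, then
$$\Big|\int\psi\,(T_{1,n_1}\wedge\dots\wedge T_{k,n_k}-S)\wedge\theta\Big|\leq CAd^{-n}.$$
\end{lem}

\begin{proof}
Changing one factor at a time gives terms $\int(u_{i,n_i}-u_{i,\infty})\,dd^c(\psi\theta)\wedge R$, where $R$ is a product of $k-1$ currents with uniformly bounded potentials. Let $v$ be smooth, psh and bounded by $A$. By the Chern--Levine--Nirenberg inequality, the masses of $R$, $dd^cv\wedge R$ and $dv\wedge d^cv\wedge R$ on $\supp\theta$ are at most $C$, $CA$ and $CA^2$. By Cauchy--Schwarz, $dd^c(\psi\theta)\wedge R$ has mass at most $CA$.
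\end{proof}

\subsection{Laminar and woven currents}\label{subs:lamin}

A positive current is \emph{woven} if it can be written $R=\int[D_\alpha]\,d\nu(\alpha)$. Here the \emph{leaves} $D_\alpha$ form a measurable family of connected $p$-dimensional complex submanifolds, not necessarily closed. It is \emph{laminar} if the leaves can be chosen \emph{compatible}: any two meet in a subset which is open in both. It is \emph{uniformly woven} in an open set if it is an integral of closed positive analytic cycles of bounded volume there. See \cite{BLS,Di,Du5}.

We call $S$ \emph{strongly approximable} if every point has a coordinate neighborhood $U'$ and a constant $C$ with the following property. For all small $r$ and every finite family of disjoint balls $B_j\subset U'$ of radius $r$, there are uniformly woven currents $R_j\leq S$ in $B_j$ such that
$$\sum_j\sigma_{S-R_j}(B_j)\leq Cr^2 .$$
This is the notion of \cite{Du1,Du5}, with balls in place of cubes.

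\begin{lem}\label{lem:fatou}
Let $R=\int[D_\alpha]\,d\nu\leq S$ be woven, and let $v$ be a continuous psh function with $dd^cv\wedge S=0$. Then $v$ is pluriharmonic on almost every leaf. In particular, the $a_i$ are passive along almost every leaf.
\end{lem}

\begin{proof}
Let $v_j\to v$ be smooth psh approximations, converging locally uniformly, and let $\chi\geq0$ be a test function. Then
$$\int\Big(\int_{D_\alpha}\chi\,dd^cv_j\wedge\beta^{p-1}\Big)d\nu\leq\int\chi\,dd^cv_j\wedge S\wedge\beta^{p-1}\longrightarrow0.$$
Conclude by Fatou's lemma and the lower semicontinuity of mass on $D_\alpha$.
\end{proof}

\section{Curvature of the level sets}\label{sec:curv}

Let $s_1\geq\dots\geq s_k$ denote singular values. Let $e_j$ be the $j$-th elementary symmetric function of the numbers $s_i(d\xi_n)^2$. Equivalently, $e_j$ is the sum of the squared moduli of the minors of order $j$ of $d\xi_n$. Put
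$$P_n=\det(I+d\xi_n\,d\xi_n^*)=\sum_{j=0}^ke_j,\qquad E_n=P_n-e_k,$$
and note that $e_k=(\Jac\xi_n)^2$. Up to a constant, $e_j$ is the density of $(d^n\sum_iT_{i,n})^j\wedge\beta^{m-j}$. Therefore
\begin{equation}\label{eq:dens}
\sigma_n=c\,d^{-kn}e_k\,\mathrm{Leb},\qquad\int_KE_n\,d\mathrm{Leb}\leq Cd^{(k-1)n}.
\end{equation}
The chain rule gives
\begin{equation}\label{eq:chain}
d\xi_{n+1}=\mathsf D_n\,d\xi_n+\mathsf B_n,\qquad\mathsf D_n=\mathrm{diag}\big(f_\la'(a_i^n)\big),\qquad\|\mathsf B_n\|\leq C.
\end{equation}
In particular $0\leq\log P_n\leq C(n+1)$.

The plan is to show that $\mathsf B_n$ is negligible outside a set of exponentially small measure. Then $\log\Jac\xi_n$ behaves like a Birkhoff sum of $\log|f'|$. Fix $\e>0$ with $M^{k\e}\leq d^{1/4}$, and write $q=\lfloor\e n\rfloor$.

\subsection{Expansion}

\begin{lem}\label{lem:exp}
If $\delta$ is small enough, then for all $n\leq N\leq\infty$,
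$$\sigma_N\big(K\cap\{s_k(d\xi_n)\leq e^{\delta n}\}\big)\leq Ce^{-\delta n}.$$
\end{lem}

\begin{proof}
Let $t=e^{2\delta n}$ and $\psi=\log(P_n+tE_n)-\log P_n\geq0$. Where $s_k^2\leq t$ we have $e_k\leq te_{k-1}$, hence $P_n\leq2tE_n$ and $\psi\geq\log(3/2)$. So it suffices to bound $\int\chi\psi\,d\sigma_N$, for a cutoff function $\chi$ equal to $1$ on $K$.

The squared modulus of a minor with set of rows $I$ has the form $|g|^2\exp(-4d^n\sum_{i\in I}u_{i,n})$ with $g$ holomorphic. Since a sum of log-psh functions is log-psh, both $\log P_n$ and $\log(P_n+tE_n)$ become psh after adding $4d^n\sum_iu_{i,n}$. Thus $\|\psi\|_*\leq Cd^n$. By Lemma \ref{lem:compare}, if $N>n+q$ we may replace $N$ by $n+q$ at a cost $Cd^{-q}$.

Assume now that $N\leq n+q$. The form $T_{i,N}$ is $d^{-n}$ times the pull-back of $\hat T_{N-n}$ by $\la\mapsto(\la,a_i^n(\la))$. Hence $T_{i,N}\leq CM^qd^{-n}(\beta+d^nT_{i,n})$, and $\sigma_N\leq CM^{kq}d^{-kn}P_n\,\mathrm{Leb}$. As $\psi P_n\leq tE_n$, \eqref{eq:dens} gives
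$$\int\chi\psi\,d\sigma_N\leq CM^{kq}\,t\,d^{-n}\leq Ce^{2\delta n}d^{-3n/4}.\qedhere$$
\end{proof}

\subsection{Equidistribution}

\begin{lem}\label{lem:equi}
If $\delta$ is small enough, then for every smooth real function $\phi$ on $\bb\times\pu$ and all $n\leq N\leq\infty$,
$$\Big|\int\phi(\la,a_i^n)\,S_N\wedge\theta-\int\langle\mu_{\la,N-n},\phi(\la,\cdot)\rangle\,S\wedge\theta\Big|\leq C\|\phi\|_{C^3}\,e^{-\delta n}.$$
\end{lem}

\begin{proof}
Take $i=1$. If $N>n+q$, replace $N$ by $n+q$ in both integrals. By \eqref{eq:fiber}, \eqref{eq:star} and Lemma \ref{lem:compare}, this costs $C\|\phi\|_{C^2}d^{-q}$. So we assume that $r=N-n\leq q$, and put $A=M^q\|\phi\|_{C^3}\leq d^{n/4}\|\phi\|_{C^3}$.

The form $\Omega=\phi\,\hat T_r$ has $C^3$ norm at most $CA$. Its integral on the fiber over $\la$ is $h(\la)=\langle\mu_{\la,r},\phi(\la,\cdot)\rangle$. Applying the Green operator of $\pu$ on each fiber, we write
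$$\Omega=h\,\omega+dd^cg+\Omega',$$
where $\Omega'$ vanishes on the fibers, and $\|h\|_{C^2}$, $\|g\|_{C^2}$, $\|\Omega'\|_{C^0}$ are at most $CA$. Because $\Omega'$ has no $dz\wedge d\bar z$ term,
$$\pm\Omega'\leq CA\,(d^{-n/2}\omega+d^{n/2}\beta).$$
With $\hat a(\la)=(\la,a_1^n(\la))$ we get
$$\phi(\la,a_1^n)\,T_{1,N}=d^{-n}\hat a^*\Omega=h\,T_{1,n}+d^{-n}dd^c(g\circ\hat a)+d^{-n}\hat a^*\Omega'.$$
Multiply by $T_{2,N}\wedge\dots\wedge T_{k,N}\wedge\theta$ and integrate. The first term gives $\int h\,S\wedge\theta+O(Ad^{-n})$, by Lemma \ref{lem:compare}. The second gives $O(Ad^{-n})$, by Stokes' formula. The third gives $O(Ad^{-n/2})$, since $\pm d^{-n}\hat a^*\Omega'\leq CAd^{-n/2}(T_{1,n}+\beta)$.
\end{proof}

We fix $\delta$ so that both lemmas hold. Lemma \ref{lem:equi} will be applied to the truncations
$$\ell_t(\la,z)=\tfrac12\log\big(|f_\la'(z)|^2+t^2\big),\qquad0\leq t\leq1,$$
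which satisfy $\|\ell_t\|_{C^3}\leq Ct^{-6}$ for $t>0$.

\begin{lem}\label{lem:trunc}
For $\la\in\bb$ and $r\leq\infty$, we have $0\leq\langle\mu_{\la,r},\ell_t-\ell_0\rangle\leq Ct^c$ and $|\langle\mu_{\la,r},\ell_0\rangle-L(\la)|\leq Cd^{-r}$.
\end{lem}

\begin{proof}
For $Z$ above $z$, we have $|f_\la'(z)|=d^{-1}|\det DF_\la(Z)|\,\|Z\|^2\|F_\la(Z)\|^{-2}$. Hence $dd^c_z\ell_t\geq-C\omega$, so $dd^c_z\ell_t$ has bounded mass. Now \eqref{eq:fiber} gives the second estimate.

The homogeneous polynomial $\det DF_\la$ has degree $2d-2$. Its norm is bounded below, because $\int|f_\la'|^2\omega=d$. Factoring it and using H\"older's inequality, we get $\int|f_\la'|^{-1/d}\omega\leq C$. Also $\ell_t-\ell_0\leq C(t/|f_\la'|)^{1/d}$, and $\mu_{\la,j}\leq CM^j\omega$. With \eqref{eq:fiber} this gives
$$\langle\mu_{\la,r},\ell_t-\ell_0\rangle\leq C(M^jt^{1/d}+d^{-j})$$
for all $r$ and all integers $j\ge0$. Choose $j$ to be a small multiple of $\log(1/t)$.
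\end{proof}

\subsection{The curvature formula}

Put $t_n=e^{-\delta n/13}$ and
$$\G_n=\big\{\la:\ s_k(d\xi_n)\geq e^{\delta n}\ \text{ and }\ |f_\la'(a_i^n)|\geq t_n\text{ for all }i\big\}.$$
For $n\geq1$, the nonnegative function $\ell_{t_n}-\ell_{t_n^2}$ is bounded below by a positive constant where $|f'|\leq t_n$. Its $C^3$ norm is at most $Ct_n^{-12}$. The three previous lemmas thus give
\begin{equation}\label{eq:good}
\sigma_N(K\setminus\G_n)\leq Ce^{-cn}\qquad(n\leq N\leq\infty).
\end{equation}
On $\G_n$ we have $s_k(\mathsf D_n\,d\xi_n)\geq e^{\delta n/2}$. By \eqref{eq:chain}, the singular values of $d\xi_{n+1}$ differ from those of $\mathsf D_n\,d\xi_n$ by at most $C$. Hence
\begin{equation}\label{eq:jac}
\Jac\xi_{n+1}=|\det\mathsf D_n|\,\Jac\xi_n\,\big(1+O(e^{-\delta n/2})\big)\quad\text{on }\G_n.
\end{equation}

Theorem \ref{theo:curv} is the case $\theta=dd^c\theta'$ of the next statement.

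\begin{prop}\label{prop:curv}
For every finite $N$,
$$\Big|\int\log(\Jac\xi_N)\,S_N\wedge\theta-kN\int L\,S\wedge\theta\Big|\leq C.$$
\end{prop}

\begin{proof}
For $n<N$ let
$$\rho_n=\tfrac12\log P_{n+1}-\tfrac12\log P_n-\sum_i\ell_{t_n^2}(\la,a_i^n).$$
Everywhere on $\bb$ we have $|\rho_n|\leq C(n+1)$. On $\G_n$, the comparison of singular values above shows that
$$\tfrac12\log P_{n+1}-\tfrac12\log P_n=\log|\det\mathsf D_n|+O(e^{-\delta n/2}).$$
On the same set, $0\leq(\ell_{t_n^2}-\ell_0)(\la,a_i^n)\leq t_n^2$. So $\rho_n$ is exponentially small on $\G_n$, and \eqref{eq:good} implies $\sum_{n<N}\int_K|\rho_n|\,d\sigma_N\leq C$.

By Lemmas \ref{lem:equi} and \ref{lem:trunc},
$$\int\ell_{t_n^2}(\la,a_i^n)\,S_N\wedge\theta=\int L\,S\wedge\theta+O\big(e^{-cn}+d^{-(N-n)}\big).$$
Summing over $i$ and over $n<N$ proves the desired estimate with $\frac12\log P_N$ in place of $\log\Jac\xi_N$. Finally, at time $N$ we have $e_k\log(P_N/e_k)\leq E_N$. By \eqref{eq:dens},
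$$0\leq\int_K\big(\tfrac12\log P_N-\log\Jac\xi_N\big)\,d\sigma_N\leq Cd^{-N}.\qedhere$$
\end{proof}

Suppose that $p=1$, and let $V_w=\xi_N^{-1}(w)$ be a regular fiber, with Gauss curvature $\kappa\leq0$ for the Euclidean metric. The maximal minors of $d\xi_N$ define a nonvanishing holomorphic vector field tangent to $V_w$. Its norm is a constant multiple of $\Jac\xi_N$. Hence $|\kappa|\,d\mathrm{Area}=2\pi\,dd^c\log\Jac\xi_N$ on $V_w$. Taking $\theta=dd^c\chi$, with $\chi$ a cutoff function, we obtain:
\begin{equation}\label{eq:bounded}
\text{if }p=1\text{ and }\tbif\wedge S=0,\text{ then}\quad d^{-kN}\int\Big(\int_{V_w\cap K}|\kappa|\Big)dw\leq C.
\end{equation}

\section{Laminarity outside the support}\label{sec:lamin}

Until the proofs of the theorems at the end of this section, we assume that $\tbif\wedge S=0$ on $2\bb$. The integer $p\geq1$ is arbitrary.

\subsection{Size of the level sets}

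Let $V$ be a smooth closed complex curve in an open set $\Omega\subset\cc^m$, and denote its intrinsic balls by $B_V$. Say that $z\in V$ is \emph{$r$-flat} if $|\kappa|\leq4r^{-2}$ on $B_V(z,r/2)$. Recall that $|\kappa|$ is a constant multiple of the squared norm of the second fundamental form. So near an $r$-flat point, $V$ contains a graph of small slope over a disk of radius $cr$ in the tangent line.

\begin{lem}\label{lem:curve}
The points of $V$ which are at distance more than $5r$ from $\partial\Omega$ and are not $r$-flat have total area at most $Cr^2\int_V|\kappa|$. Here $C$ depends only on $m$.
\end{lem}

\begin{proof}
We first show that such a point $z$ satisfies $\int_{B_V(z,r)}|\kappa|\geq\e_0$, for some $\e_0=\e_0(m)>0$. The argument is that of Choi and Schoen \cite{CS}. The function $(r-\dist_V(z,\cdot))^2|\kappa|$ on $\overline{B_V(z,r)}$ has a maximum larger than $1$, at a point $z'$. Let $\rho=|\kappa(z')|^{-1/2}$. Then $B_V(z',\rho/2)\subset B_V(z,r)$, and $|\kappa|\leq4\rho^{-2}$ on this smaller ball. It thus contains the graph of a holomorphic map $\gamma$ over a disk of radius $c\rho$ in $T_{z'}V$, with $\|\gamma'\|\leq1$ and $\|\gamma''(0)\|\geq c/\rho$. On this graph $|\kappa|\geq c\|\gamma''\|^2$. The submean inequality for $\|\gamma''\|^2$ proves the claim.

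Let $X$ be a maximal $2r$-separated set of such points, for the intrinsic distance. Then $\#X\leq\e_0^{-1}\int_V|\kappa|$, and it remains to bound the area of the $2r$-neighborhood of $X$. Use geodesic polar coordinates $(t,\vartheta)$ around each $x\in X$. The area element is $G\,dt\,d\vartheta$, where $G(0)=0$, $G_t(0)=1$ and $G_{tt}=|\kappa|G$. Stop each ray at the last time $\tau(x,\vartheta)\leq2r$ at which it minimizes the distance to $X$. The open rays so obtained are disjoint, and they cover the neighborhood up to a null set. For $t\leq\tau$ we have $G(t)\leq t(1+\int_0^\tau|\kappa|G)$. So the area is at most $2r^2(2\pi\#X+\int_V|\kappa|)$.
\end{proof}

As in \cite{Du5}, a submanifold \emph{has size $r$ at $z$} if it contains a graph of slope at most $1$ over the ball of radius $r$ in its tangent space at $z$. Let $Y_{N,r}$ be the set of points which lie on a regular fiber of $\xi_N$ and at which this fiber has size $r$.

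\begin{prop}\label{prop:size}
For all finite $N$ and all small $r$, we have $\sigma_N(K\setminus Y_{N,r})\leq Cr^2$.
\end{prop}

\begin{proof}
By the Cauchy--Binet formula, for every $p$-plane there is a coordinate projection $\pi:\cc^m\to\cc^p$ whose determinant on that plane has modulus at least $\binom mp^{-1/2}$. Fix $\pi$. Let $X_\pi$ be the set of points of $K$, on regular fibers $V_w$, where this holds for the tangent plane of $V_w$. It suffices to work on $X_\pi$. There the volume of $V_w$ is comparable to the pull-back by $\pi$ of Lebesgue measure.

Fix a line $e\in\mathbb P^{p-1}$, and consider the parallel affine subspaces $H=\pi^{-1}(y+e)$, $y\in e^\perp$. They have dimension $k+1$. By slicing, the restriction of $\tbif\wedge S$ to almost every $H$ vanishes. The bounds \eqref{eq:C0} pass to restrictions. So \eqref{eq:bounded} holds for the curves $V_w\cap H$ on a fixed neighborhood of $K$, with a constant independent of $H$.

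Call $e$ \emph{good} for $z\in X_\pi$ if the curve $V_w\cap H$ through $z$ is smooth and $z$ is $r$-flat for it. By Sard's theorem, Lemma \ref{lem:curve} and Fubini's theorem, the points for which a given $e$ is not good have $\sigma_N$-measure at most $Cr^2$. By Markov's inequality, outside a set of measure $2Cr^2$, at least half of the lines $e$ are good.

Let $z$ be such a point, and let $\gamma$ be the germ at $\pi(z)$ of the inverse of $\pi|_{V_w}$. Along each good line, $\gamma$ extends to the disk of radius $cr$, with $\|\gamma-z\|\leq r$. We now use the Sibony--Wong theorem \cite{SW}: a germ of holomorphic function which extends with bound $A$ to the disks of radius $\rho$ on a set of lines of measure at least $1/2$ extends, with the same bound, to the ball of radius $c\rho$. Thus $\gamma$ extends to a ball of radius $c'r$, with $\|\gamma-z\|\leq Cr$. By the identity principle, its image lies in $V_w$. Cauchy's estimates give $\|d^2\gamma\|\leq C/r$ on a smaller ball, so $V_w$ has size $c''r$ at $z$. Rescaling $r$ finishes the proof.
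\end{proof}

\subsection{Construction of the leaves}

\begin{prop}\label{prop:woven}
In every open set $U\Subset\bb$, the current $S$ is woven. More precisely, for a suitable orthogonal projection $\pi$ onto $\cc^p$, it is an integral of graphs over dyadic cubes of $\cc^p$.
\end{prop}

\begin{proof}
Lift $\sigma_N|_U$ to $\overline U\times\mathrm{Gr}(p,m)$ by means of the tangent planes of the fibers, and pass to a convergent subsequence. By Fubini's theorem, for almost every $\pi$ the limit gives no mass to the planes on which $\pi$ is singular. Fix such a $\pi$. Then for each $\eta>0$ there is $\tau>0$ with the following property: for large $N$, the points of $U$ where the determinant of $\pi$ along the fiber has modulus less than $\tau$ have $\sigma_N$-measure at most $\eta$.

Let $Q$ be an open dyadic cube of generation $j\geq1$, and $2Q$ the concentric double cube. Let $\mathcal H_Q$ be the compact space of holomorphic graphs over $2Q$ which stay in $U$, at distance at least $1/j$ from $\partial U$. For $\gamma\in\mathcal H_Q$, let $\Gamma_\gamma$ be its part over $Q$. Call $\Gamma_\gamma$ a \emph{plaque} of a regular fiber $V_w$ if it is contained in $V_w$, but in no such graph of an earlier generation. Distinct plaques of $V_w$ are disjoint.

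Define a measure on $\mathcal H_Q$ by $\nu_{N,Q}=d^{-kN}\int\sum\delta_\gamma\,dw$, where the sum is over the plaques of $V_w$ above $Q$. Its mass is at most $C\sigma_N(U)/\mathrm{Leb}(Q)$. By a diagonal argument, we may assume that $\nu_{N,Q}\to\nu_Q$ for all $Q$. Put
$$S_N^J=\sum_{Q\text{ of generation}\,\leq J}\ \int[\Gamma_\gamma]\,d\nu_{N,Q}\ \leq\ S_N .$$
As $N\to\infty$, it converges to the current $S^J\leq S$ built in the same way from the $\nu_Q$.

Given $K\subset U$, $r$ and $\tau$, there is $J$ such that almost every point of $K\cap Y_{N,r}$ with determinant at least $\tau$ lies on a plaque of generation at most $J$. By Proposition \ref{prop:size}, for large $N$ the mass of $S_N-S_N^J$ on $K$ is at most $Cr^2+\eta$. Hence $S^J$ increases to $S$, that is, $S=\sum_Q\int[\Gamma_\gamma]\,d\nu_Q$.
\end{proof}

\subsection{Compatibility}

When $k=1$, limits of disjoint graphs are compatible by Hurwitz' theorem. In higher codimension they may cross, and we use the dynamics instead.

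\begin{lem}\label{lem:unique}
Let $D$ be a $p$-dimensional submanifold along which all the $a_i$ are passive, and let $\la_0\in D$.
\begin{enumerate}
\item Suppose that $s_k(d\xi_n(\la_0))\to\infty$. Then every submanifold through $\la_0$ along which all the $a_i$ are passive is contained in $D$ near $\la_0$.
\item Suppose that $D$ is stable and that $\la_0\in\G_n$ for all large $n$. Then $s_k(d\xi_n)\to\infty$ uniformly on a neighborhood of $\la_0$ in $D$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose coordinates $(x,y)\in\cc^k\times\cc^p$ centered at $\la_0$, with $D=\{x=0\}$. As $\partial_y\xi_n(\la_0)$ is bounded, $s_k(\partial_x\xi_n(\la_0))\to\infty$. Let $(x(t),y(t))$ be a disk through $\la_0$ along which $(\xi_n)$ is normal. Comparing it with $(0,y(t))$ by Lemma \ref{lem:taylor}, we get $x\equiv0$.

(2) Fix a large $n_0$, and put $\Pi_n=\mathsf D_{n-1}\cdots\mathsf D_{n_0}$. Its diagonal entries are $\varpi_{i,n}=(f_\la^{n-n_0})'(a_i^{n_0})$. At $\la_0$, for $n\geq n_0$, we have $\|da_i^n\|\geq e^{\delta n}$ and, by \eqref{eq:chain},
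$$\|da_i^{n+1}\|=|f'(a_i^n)|\,\|da_i^n\|\,\big(1+O(e^{-\delta n/2})\big).$$
So $\log|\varpi_{i,n}(\la_0)|\geq\delta n-O(1)$. In particular $z_i=a_i^{n_0}(\la_0)$ lies in $J_{\la_0}$.

Let $h_\la$ be the holomorphic motion of the Julia set over a ball in $D$ around $\la_0$. The marked point $h_\la(z_i)$ is passive, so it equals $a_i^{n_0}$ by Lemma \ref{lem:taylor}. A point of the Julia set is critical exactly when the map restricted to the Julia set is not locally injective there. This property is preserved by $h_\la$. Hence $\varpi_{i,n}$ does not vanish on the ball.

By the equicontinuity of $(a_i^n)$, on a smaller ball $\log|\varpi_{i,n}|$ differs from a pluriharmonic function by a uniformly bounded amount. It is at most $Cn$. Harnack's inequality then gives $\log|\varpi_{i,n}|\geq\delta n/2-O(1)$ on a neighborhood of $\la_0$ in $D$ which does not depend on $n$. On this neighborhood,
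$$\Pi_n^{-1}d\xi_n=d\xi_{n_0}+\sum_{j=n_0}^{n-1}\Pi_{j+1}^{-1}\mathsf B_j$$
converges uniformly. By \eqref{eq:jac}, the limit has rank $k$ at $\la_0$, hence nearby. We conclude from $s_k(d\xi_n)\geq s_k(\Pi_n)\,s_k(\Pi_n^{-1}d\xi_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:marked}(1)]
Up to a $\sigma_S$-null set, $U$ is a countable disjoint union of open sets to which Proposition \ref{prop:woven} applies. By Lemma \ref{lem:fatou}, applied to $L$ and to the $u_{i,\infty}$, almost every resulting graph is stable and the $a_i$ are passive along it. By \eqref{eq:good} with $N=\infty$ and the Borel--Cantelli lemma, almost every point of almost every graph belongs to $\G_n$ for all large $n$.

Cut each graph into its pieces over the maximal dyadic cubes on which $s_k(d\xi_n)\to\infty$ uniformly. This operation is measurable, and by Lemma \ref{lem:unique}(2) it loses no mass. By Lemma \ref{lem:unique}(1), any two pieces have the same germ at each common point. So they are compatible.
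\end{proof}

Compact families of these pieces form laminations. By inner regularity, $S$ is thus also locally an increasing limit of uniformly laminar currents, as in \cite{BLS,Du5}.

\begin{proof}[Proof of Theorem \ref{theo:main}]
Outside a proper analytic subset of $\Lambda$, the critical points can be locally marked. The current $\tbif^k$ gives no mass to this subset, since $L$ is bounded locally. In a chart with marked critical points, $\tbif^k$ is a finite sum of currents $S=T_{c_{i_1}}\wedge\dots\wedge T_{c_{i_k}}$. Outside $\supp(\tbif^{k+1})$, each of them satisfies $\tbif\wedge S=0$.

Decompose each $S$ as in the previous proof. All the leaves are stable, so \emph{every} critical point is passive along them. Lemma \ref{lem:unique}(1) then shows that leaves coming from different summands are compatible as well.
\end{proof}

\section{Rigidity and non laminarity on the support}\label{sec:non}

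We no longer assume that $\tbif\wedge S=0$.

\subsection{Leaves are stable}

\begin{prop}\label{prop:dense}
For $\sigma_S$-almost every $\la$, the orbit of $a_1(\la)$ accumulates at every point of $J_\la$.
\end{prop}

\begin{proof}
Let $O\subset\pu$ be a disk from a countable basis, and let $\phi\geq0$ be smooth with $\{\phi>0\}=O$. By Lemma \ref{lem:equi} with $N=\infty$, the functions $\phi(a_1^n)$ converge to $\langle\mu_\la,\phi\rangle$ for the weak-$*$ topology of $L^\infty(\bb,\sigma_S)$. Let $X$ be the set of $\la\in\bb$ such that $O$ meets $J_\la$ and $a_1^n(\la)\notin O$ for all $n\geq n_0$. Then $\int_X\langle\mu_\la,\phi\rangle\,d\sigma_S=0$. The integrand is positive on $X$, so $X$ is null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:marked}(2)]
Along almost every leaf, $a_1$ is passive by Lemma \ref{lem:fatou}. Since $\sigma_R\leq\sigma_S$, almost every leaf contains a parameter as in Proposition \ref{prop:dense}. By Lemma \ref{lem:dense}, such a leaf is stable.

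If $R=\int[W]\,d\nu(W)$ is uniformly woven, it follows that $L$ is pluriharmonic on the regular part of almost every cycle $W$. As $L$ is locally bounded, $dd^cL\wedge[W]$ does not charge the singular part. So $\tbif\wedge R=0$.
\end{proof}

\subsection{Strong approximability}

\begin{proof}[Proof of Theorem \ref{theo:marked}(3)]
Assume that $\tbif\wedge S=0$, and let $B\subset K$ be a ball of small radius $r$. Consider the components $W$ of $V_w\cap2B$ which contain a point of $B\cap Y_{N,4r}$. Such a component lies in a graph of size $4r$, so its volume is between $cr^{2p}$ and $Cr^{2p}$. Put $R_N=d^{-kN}\int\sum[W]\,dw\leq S_N$. By Bishop's compactness theorem, a subsequence of $(R_N)$ converges to a uniformly woven current $R\leq S$. Along this subsequence,
$$\sigma_{S-R}(B)\leq\liminf\sigma_N(B\setminus Y_{N,4r}).$$
For finitely many disjoint balls, use a common subsequence and sum. Proposition \ref{prop:size} gives the bound $Cr^2$.

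For the converse we adapt the argument of \cite{Du1}. Let $B_j$ and $R_j$ be as in the definition, and let $\la_j$ be the center of $B_j$. Let $\chi_j$ be a cutoff function in $B_j$, equal to $1$ on $\frac12B_j$, with $\|\chi_j\|_{C^2}\leq Cr^{-2}$. By part (2), $\tbif\wedge R_j=0$. Therefore
$$\sum_j\int\chi_j\,\tbif\wedge S\wedge\beta^{p-1}=\sum_j\int\big(L-L(\la_j)\big)\,dd^c\chi_j\wedge(S-R_j)\wedge\beta^{p-1}\leq C\max_j\,\mathrm{osc}_{B_j}L .$$
The right-hand side tends to $0$ with $r$. A compact subset of $U'$ is covered by the half-balls of a bounded number of such families. So $\tbif\wedge S=0$.
\end{proof}

\subsection{Laminations of positive area}

In this paragraph $T$ is a positive closed $(1,1)$-current with continuous potential in the bidisk $\dd^2$, with coordinates $(x,y)$. Let $(h_y)_{y\in\dd}$ be a holomorphic motion of a compact set $Z$, with $h_0=\mathrm{id}$ and $|h_y|\leq1/2$. The graphs $\Delta_z=\{x=h_y(z)\}$, $z\in Z$, form a \emph{flow box}.

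\begin{prop}\label{prop:area}
Suppose that $T=\int[D_\alpha]\,d\nu$ is woven, and that almost every $D_\alpha$ has no isolated intersection point with any $\Delta_z$. Then $T\wedge[\Delta_z]=0$ for Lebesgue almost every $z\in Z$.
\end{prop}

\begin{proof}
Extend $(h_y)$ to a holomorphic motion of $\cc$ \cite{Sl}. Locally in $y$, the maps $h_y$ are uniformly quasiconformal, hence bounded in $W^{1,2}_{\rm loc}$. So $y\mapsto\partial h_y$ is holomorphic with values in $L^2_{\rm loc}$. Summing its Taylor series, we find that for almost every $z$, the function $y\mapsto\partial h_y(z)$ is holomorphic on $\dd$, with value $1$ at the origin. Its zeros are discrete, and the measure $T\wedge[\Delta_z]$ has no atoms.

If the conclusion fails, there are therefore a disk $Y\Subset\dd$ and a compact set $Z'\subset Z$ of positive area with two properties. First, $|\partial h_y(z)|$ is bounded below on $Z'\times Y$. Second, $T\wedge[\Delta_z]$ is nonzero above $Y$ for every $z\in Z'$.

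Above $Y$, put
$$v(x,y)=\int_{Z'}\log|x-h_y(z)|\,d\mathrm{Leb}(z),\qquad W=dd^cv=\int_{Z'}[\Delta_z]\,d\mathrm{Leb}(z).$$
Then $T\wedge W\neq0$. The Jacobian of $h_y$ is bounded below on $Z'$, and the slopes of the $\Delta_z$ are bounded above $Y$. Hence $v$ is continuous and $W\leq C\beta$.

On a component of $D_\alpha$ above $Y$, each function $x-h_y(z)$ is either zero-free or identically zero. The latter happens for at most one $z$. So $v$ is harmonic on $D_\alpha$. Let $W_j\leq C\beta$ be regularizations of $W$ by convolution, and let $\chi$ be a test function supported above $Y$. Then $\int_{D_\alpha}\chi W_j\to0$, and these integrals are dominated by $C\int_{D_\alpha}|\chi|\beta$. By dominated convergence $T\wedge W=0$, a contradiction.
\end{proof}

In both applications below, a dense set of graphs $\Delta_z$ is locally defined by requiring that a given critical point $c$ land on a repelling cycle. In this situation,
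\begin{equation}\label{eq:active}
\text{$c$ is active on a disk $D$ at every isolated point of $D\cap\Delta_z$.}
\end{equation}
Indeed, by Hurwitz' theorem $D$ has isolated intersections, arbitrarily close to this point, with graphs from the dense set. Lemma \ref{lem:taylor} then excludes passivity.

\subsection{A non laminar bifurcation current}

\begin{proof}[Proof of Theorem \ref{theo:non}(1)]
By Buff and Ch\'eritat \cite{BC}, there is a polynomial $P(z)=e^{2\pi i\vartheta}z+z^2$, with $\vartheta$ real, whose Julia set $J(P)$ has positive area. Let $\Lambda=\{\la=(x,y):|x|,|y|<10\}$. For a small $\e\neq0$, set
$$f_\la(z)=P(z)(1-\e^2z^2)^2+\tfrac12\e^2z^2\big((1-\e z)x+(1+\e z)y\big).$$

\emph{The dynamical plane.} As $\e\to0$, the polynomial $\e^2f_\la(\zeta/\e)$ tends to $\zeta^2(1-\zeta^2)^2$. The two critical points near $\zeta=\pm1/\sqrt3$ escape. The other three, $c_0$ and $c_\pm$, lie near $\zeta=0$ and $\zeta=\pm1$. The critical values $v_\pm=f_\la(c_\pm)$ are holomorphic in $(\e,\la)$, and direct computation gives $v_-=x+O(\e)$ and $v_+=y+O(\e)$. The preimage of $U=\{|z|<2/|\e|\}$ consists of three disks $U_0,U_\pm\Subset U$ around $c_0,c_\pm$. They have diameter $O(|\e|^{-1/2})$, and each is mapped onto $U$ with degree $2$.

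The quadratic-like map $f_\la:U_0\to U$ has an indifferent fixed point at $0$. So its filled Julia set $K'_\la$ contains $c_0$, and all its other cycles are repelling \cite{DH}. Thus $c_0$ is passive and $\tbif=T_{c_+}+T_{c_-}$.

\emph{The flow box.} We have $K'_\la\subset\{|z|\leq3\}$, and on bounded sets $f_\la$ is holomorphic in $\e$ and equals $P$ at $\e=0$. Following the repelling cycles and applying the $\lambda$-lemma, we get $\partial K'_\la=g_{\e,\la}(J(P))$. Here $g_{\e,\la}=\mathrm{id}+O(\e)$ is a holomorphic motion in $(\e,\la)$.

For $z\in J(P)$, Rouch\'e's theorem shows that $\Delta_z=\{v_-=g_{\e,\la}(z)\}$ is a graph over the $y$-disk, which depends holomorphically on $\e$. These graphs form a flow box. Its transversal is the image of $J(P)$ under a holomorphic motion in $\e$, so it has positive area. Property \eqref{eq:active} holds for $c_-$.

On each $\Delta_z$, the equation $v_+=g_{\e,\la}(z_0)$, with $z_0$ the repelling fixed point of $P$, has an isolated solution. So $c_+$ is active there, and $\tbif\wedge[\Delta_z]\neq0$.

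Suppose that $\tbif$ is woven. By Proposition \ref{prop:area}, we reach a contradiction if we show that a generic leaf $D$ has no isolated intersection with any $\Delta_z$. Let $G^\pm$ be the escape rate of $c_\pm$. We use two properties of a generic leaf.
\begin{enumerate}[(a)]
\item $G^+G^-=0$ on $D$. Indeed $D\subset\supp(\tbif)$.
\item At almost every point of $D\cap\{G^\mp>0\}$, the orbit of $c_\pm$ accumulates on all of $J_\la$. Indeed $\tbif=T_{c_\pm}$ on $\{G^\mp>0\}$, so Proposition \ref{prop:dense} applies.
\end{enumerate}
Let $\la_0$ be an isolated point of $D\cap\Delta_z$. By \eqref{eq:active}, $c_-$ is active on $D$ at $\la_0$.

\emph{We claim that $G^+=0$ near $\la_0$ in $D$.} Otherwise there are $\la_j\to\la_0$ in $D$ with $G^+(\la_j)>0$. Fix a disk $D'\Subset D$ around $\la_0$, and let $\Omega_j$ be the component of $D'\cap\{G^+>0\}$ containing $\la_j$. By the maximum principle, $\overline{\Omega_j}$ meets $\partial D'$. By (a), the itinerary of $v_-$ with respect to $U_0,U_+,U_-$ is defined on $\Omega_j$, and it is constant there. By (b), it leaves $U_0$, at a first time $n_j$. Since $\la_j\to\la_0$, we have $n_j\to\infty$.

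Passing to a subsequence, we may assume that the exit is always into the same disk, say $U_+$. Let $U'$ be the disk with center $1/\e$ and radius $1/(2|\e|)$. It contains $U_+$ and avoids $K'_\la$. So the inverse branches of $(f_\la|_{U_0})^n$ are holomorphic on $\Lambda\times U'$. For one such branch $\psi_j$, we have $v_-=\psi_j(\la,f_\la^{n_j}(v_-))$ on $\Omega_j$.

Extract a limit $\psi$ of the $\psi_j$. The map $\psi(\la,\cdot)$ takes its values in $\partial K'_\la$, so it is a constant $\psi(\la)$. Extract also a Hausdorff limit of the $\overline{\Omega_j}$. It is a continuum joining $\la_0$ to $\partial D'$, on which $v_-=\psi$. By the identity principle, $v_-\in K'_\la$ throughout $D$. Then $c_-$ is passive on $D$, which is false. The claim follows.

Thus $c_+$ is passive on a disk $D''\subset D$ around $\la_0$. Since $c_-$ is active at $\la_0$, the set $\{G^->0\}$ meets $D''$. By (b) and Lemma \ref{lem:dense}, $D''$ is stable. This again contradicts the activity of $c_-$, and completes the proof.
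\end{proof}

\subsection{Back to cubic polynomials}

\begin{proof}[Proof of Theorem \ref{theo:non}(2)]
We build a flow box out of small copies of the Mandelbrot set $\mathcal M$, using McMullen's rescaling \cite{McM2} with one more parameter.

Start from $f_0(z)=z^3-3z$, with $c=1$. It sends the critical points $\mp1$ to the repelling fixed points $\pm2$. Let $q_\pm$ be the continuations of these fixed points. Write nearby polynomials as $z^3-3(1+s)z+s'$. To first order,
$$f(-c)-q_+=\tfrac98(2s+s'),\qquad y:=f(c)-q_-=\tfrac98(-2s+s').$$
Let $\Psi$ be the entire linearizing map at $q_+$, so that $f(\Psi(w))=\Psi(\rho w)$, $\Psi(0)=q_+$ and $\Psi'(0)=1$. With $\Psi^{-1}$ its local inverse at $q_+$, the functions $X=\Psi^{-1}(f(-c))$ and $y$ are local coordinates near $f_0$.

For $f_0$ we have $\Psi(w)=2\cosh\sqrt w$. So there is a holomorphic function $w_0$ of the parameter with $\Psi(w_0)=-c$ and $b=\Psi'(w_0)\neq0$. Also $\Psi^{-1}(f(-c+\zeta))=X+a\zeta^2+O(\zeta^3)$, with $a\neq0$. Put
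$$t=ab^2\rho^n(\rho^nX-w_0),\qquad Z=ab\rho^n\zeta .$$
Fix a small $\eta$ and let $n$ be large. The equation $X=\rho^{-n}w_0+\rho^{-2n}t/(ab^2)$ can be solved for $X$ by the contraction principle. So $(t,y)$ are coordinates on an embedded bidisk $\{|t|<5,\ |y|<\eta\}$. In the coordinate $Z$, for $|Z|<10$, the map $f^{n+1}$ becomes
$$Z\longmapsto Z^2+t+E(Z,t,y),\qquad E=O(|\rho|^{-n}).$$

Consider the quadratic-like maps $Z^2+t+\varsigma E$, with $|\varsigma|<2$. For fixed $(y,\varsigma)$, they form a Mandelbrot-like family in $t$ with winding number one. We use two results of Douady and Hubbard \cite[Chapters II and IV]{DH}. The straightening map of such a family is a homeomorphism from its connectedness locus onto $\mathcal M$. In any holomorphic family of quadratic-like maps, the fiber of the straightening map over a point of $\mathcal M$ is an analytic set.

These fibers are therefore the graphs of a holomorphic motion of $\mathcal M$ over $(y,\varsigma)$, which is the identity for $\varsigma=0$. Setting $\varsigma=1$, we obtain a flow box $(\Delta_z)_{z\in\partial\mathcal M}$ of cubic polynomials. Its transversal is a quasiconformal image of $\partial\mathcal M$. Misiurewicz parameters are dense in $\partial\mathcal M$, so \eqref{eq:active} holds for $-c$. Each $\Delta_z$ crosses $\{y=0\}$, so $+c$ is active on it, and $T^+\wedge[\Delta_z]\neq0$.

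Suppose that $T^+$ is woven. By Theorem \ref{theo:marked}(2), almost all of its leaves are stable. By \eqref{eq:active}, they have no isolated intersection with the $\Delta_z$. Proposition \ref{prop:area} then forces the transversal to have zero area. Since quasiconformal maps preserve null sets, $\partial\mathcal M$ has zero area.
\end{proof}

\end{document}
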